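# Parabolic curves and asymptotic trajectories in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every germ of biholomorphism of $(\mathbb C^n,0)$ that is tangent to the identity of order $\nu$ and has an isolated fixed point has at least $\nu-1$ parabolic curves. This extends the theorems of Leau–Fatou ($n=1$) and Abate ($n=2$) to all dimensions. We also prove that an isolated zero of a real analytic vector field of index different from $1$ is the forward limit of a nonconstant trajectory. This extends Brunella's theorem from dimension three to all odd dimensions and proves the Kozlov–Treschev instability conjecture.

## 1. Results

### Parabolic curves

Let $F$ be a germ of biholomorphism of $(\mathbb C^n,0)$. Let $D\subset\mathbb C$ be a simply connected domain with $0\in\partial D$. A *parabolic curve* is an injective holomorphic map $D\to\mathbb C^n\setminus\{0\}$, tending to $0$ at $0$, whose image is $F$-invariant and consists of orbits converging to $0$.

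Suppose that $0$ is an isolated fixed point and that $F-\mathrm{id}$ has order $\nu\ge2$. Parabolic curves were known to exist in the following main cases.

- $n=1$, by the Leau–Fatou flower theorem.
- $n=2$, by Abate [A1], who obtains $\nu-1$ curves.
- Any $n$, if $F$ has a nondegenerate characteristic direction (Écalle [E], Hakim [Ha]).
- Any $n$, if $F$ has a formal invariant curve (López-Hernanz, Ribón, Sanz Sánchez and Vivas [LRSV]).

The general case was open for every $n\ge3$; see [A2] for background. Already in dimension three, formal invariant curves need not exist [GL, AT], and the natural blow-ups need not produce a nondegenerate direction [MR]. The recent papers [X1] and [X2] concern, respectively, reduced germs fixing the coordinate hyperplanes and dimension two.

For $R\geq1$ and $\varepsilon>0$, put
$$\Delta_R=\{z=t+i\eta:\ t>Re^{|\eta|/\varepsilon}\}.$$
This domain is convex. Its quotient by $z\sim z+1$ is the whole cylinder $\mathbb C/\mathbb Z$.

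**Theorem A.** *Let $F$ be a germ of biholomorphism of $(\mathbb C^n,0)$. Assume that $0$ is an isolated fixed point and that $1$ is an eigenvalue of $DF(0)$. Then there are $R,\varepsilon$, a unit vector $v$, and an injective holomorphic immersion $\varphi:\Delta_R\to\mathbb C^n\setminus\{0\}$ such that*
$$F(\varphi(z))=\varphi(z+1),\qquad \varphi(z)\to0\ \text{ and }\ \frac{\varphi(z)}{|\varphi(z)|}\to v\quad\text{as }z\to\infty .$$
*In particular, $\zeta\mapsto\varphi(1/\zeta)$ is a parabolic curve. If $F-\mathrm{id}$ has order $\nu\ge2$, there are $\nu-1$ pairwise disjoint such curves, tangent to one complex line.*

There is no condition on the other eigenvalues or on Jordan blocks.

### Asymptotic trajectories

Brunella [Br] proved that an analytic vector field on $\mathbb R^3$ with an isolated zero has a nonconstant trajectory tending to that zero in the future or in the past. His proof uses desingularization of vector fields in dimension three. The statement was open in higher odd dimensions; see [KT2].

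Kozlov and Treschev [KT1] conjectured that, in odd dimension, an isolated equilibrium of an analytic system with an invariant measure is unstable. They proved this when a quasihomogeneous truncation has an isolated zero, and showed that it fails for flat $C^\infty$ fields. Le Gal and Sanz Sánchez [LS] construct trajectories from a given formal invariant curve. The preprint [X3] treats the different problem of equilibria of mechanical systems.

Write $\operatorname{ind}V$ for the Poincaré–Hopf index at $0$.

**Theorem B.** *Let $V$ be a $C^\infty$ vector field near $0\in\mathbb R^n$ with $V(0)=0$ and $|V(x)|\ge c|x|^L$ for some $c,L>0$. If $\operatorname{ind}V\ne1$, there is a nonconstant trajectory such that $x(t)\to0$ and $x(t)/|x(t)|$ converges as $t\to+\infty$. If $V$ is polynomial, its coordinates can be taken in a Hardy field.*

By Łojasiewicz's inequality, the lower bound holds at every isolated zero of an analytic field.

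**Corollary C.** *Let $0$ be an isolated zero of a real analytic vector field $V$ on $\mathbb R^n$.*

1. *If $n$ is odd, some nonconstant trajectory tends to $0$ as $t\to+\infty$ or as $t\to-\infty$.*
2. *If $n$ is odd and $V$ preserves a measure with positive continuous density, then $0$ is Lyapunov unstable.*
3. *For any $n$, if $0$ is Lyapunov stable, then $\operatorname{ind}V=(-1)^n$.*

### The idea

Rychlewicz [R], following Brion–Carrell [BC] and Hausel–Rychlewicz [HR], studies a degenerate vector field $e$ through the zeros of the family $e+v$, where $v$ runs over the Lie algebra of a torus. When $e$ has a single zero, that multiple zero splits in the family, and the number of zeros is conserved. If a one-dimensional torus rescales $e$, then at each new zero $e$ is tangent to a torus orbit. That orbit is an invariant curve.

A general germ has no such torus. But every chart of a resolution of singularities has coordinate Euler fields $y_i\partial_i$, and we deform by $\sum\log|y_i|\,y_i\partial_i$. Conservation of the index again forces new zeros (§2). A limit of these zeros generates an ordered differential field. The work of Aschenbrenner, van den Dries and van der Hoeven turns that field into a non-oscillating solution (§3). In §§5–6 we correct this solution by a fixed point argument, in the spirit of [Ha].

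Only functions are resolved, never vector fields. Euler-type fields built on a resolution were used earlier in stability theory by Palamodov [P].

## 2. Deforming by logarithmic Euler vectors

Let $\mathcal F$ be a finite set of real polynomials on $\mathbb R^n$ that contains the coordinate functions. For $C\ge1$ and $|x|\le1$, define
$$\mathcal E(x)=\Big\{v\in\mathbb R^n:\ \big|df_x(v)-f(x)\log|f(x)|\big|\le C|f(x)|\ \text{ for all }f\in\mathcal F\Big\},$$
with $0\log0=0$. These sets are convex and uniformly bounded, and their graph is closed.

**Lemma 1.** *There is $C\ge 1$ such that $\mathcal E(x)\neq\emptyset$ for all $|x|\le1$.*

*Proof.* Discard the zero polynomial. By Hironaka's theorem [Hi], there are a real analytic manifold $Y$ and a proper surjective analytic map $\pi:Y\to\mathbb R^n$ such that, in suitable local coordinates, all the $f\circ\pi$ are units times monomials. Cover the preimage of the closed unit ball by finitely many compact boxes in such charts.

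In a box, put $w=\sum y_i\log|y_i|\,\partial_i$, a continuous vector field. For $g=f\circ\pi=u\,y^\alpha$ we have
$$dg(w)=g\log|g|+g\cdot\big(du(w)/u-\log|u|\big).$$
This is a direct computation off the coordinate hyperplanes, and it holds on them by continuity. The last bracket is bounded on the box. Hence $d\pi_y(w)\in\mathcal E(\pi(y))$ for a uniform $C$. ∎

**Lemma 2.** *Take $C$ as in Lemma 1. Let $V$ be a continuous vector field with an isolated zero at $0$ and $\operatorname{ind}V\ne1$. Every sufficiently small sphere about $0$ contains a point $x$ with $V(x)\in c\,\mathcal E(x)$ for some $c>0$.*

*Proof.* Let $|x|=r<e^{-C}$. The conditions for the coordinate functions give
$$\langle x,v\rangle\le r^2(\log r+C)<0\qquad(v\in\mathcal E(x)).\tag{1}$$
Suppose the conclusion fails on this sphere. Then the ray $\mathbb R_{\ge0}V(x)$ misses the compact convex set $\mathcal E(x)$. Take a separating vector and add a small multiple of $V(x)$ to it. This gives a vector $a$ with
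$$\langle a,V(x)\rangle>0,\qquad\langle a,v\rangle<0\quad(v\in\mathcal E(x)).$$
The graph of $\mathcal E$ is compact, so the same $a$ works near $x$. A partition of unity gives a continuous field $a(x)$ with these properties on the whole sphere.

The straight homotopy from $V$ to $a$ has no zeros. Neither has the straight homotopy from $a(x)$ to $x$, because by (1) it pairs negatively with the nonempty set $\mathcal E(x)$. Hence $\operatorname{ind}V=1$, a contradiction. ∎

## 3. Non-oscillating solutions

### Quoted results

In a valued field with valuation ring $\mathcal O$ and maximal ideal $\mathfrak o$, write $a\preceq b$ if $a\in\mathcal Ob$, and $a\prec b$ if $a\in\mathfrak ob$ with $b\neq0$. Write $a^\dagger=a'/a$.

A *pre-$H$-field* [ADH1, §10.5] is an ordered differential field with a convex valuation ring $\mathcal O$ such that

- $a>\mathcal O$ implies $a'>0$;
- $a\preceq1$ and $0\ne b\prec1$ imply $a'\prec b^\dagger$.

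It has *small derivation* if $\mathfrak o'\subset\mathfrak o$. The *$H$-closed fields* are the Liouville closed, ω-free, newtonian $H$-fields. They are pre-$H$-fields, and we use only the following facts about them.

**(F1)** Every pre-$H$-field embeds, as an ordered valued differential field, in an $H$-closed field. See [ADH1, §10.5 and Ch. 16] and [ADH2, §2].

**(F2)** Let $k$ be a common ordered subfield of the constant fields of two $H$-closed fields with small derivation. Then the two fields satisfy the same first-order sentences, in the language of ordered valued differential rings, with parameters in $k$.

This combines completeness [ADH1, 16.6.3] with quantifier elimination [ADH1, 16.0.1]. The latter uses the multiplicative inverse and two definable unary predicates. In the field of transseries, a constant $c$ satisfies either predicate exactly when $c\le0$; see [ADH2, §2]. By completeness this holds in both fields, so they induce the same structure on $k$.

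**(F3)** The field $\mathbb T$ of logarithmic-exponential transseries in $t$ is $H$-closed, with small derivation and constant field $\mathbb R$ [ADH1, 15.0.2].

**(F4)** There is a Hardy field $\mathcal H\supset\mathbb R$ that is $H$-closed with small derivation, and such that every monic linear differential operator over $\mathcal H[i]$ is a product of operators of order one.

Any maximal Hardy field has these properties [ADH3, Introduction]. The existence of one such field already follows from [H1] and [ADH1].

Recall that a Hardy field is a field of germs of real functions at $+\infty$ that is closed under differentiation. There $f\prec1$ means $f\to0$. Each element is eventually monotone and of constant sign. A bounded element $f$ converges. It also satisfies $f'=O(1/t)$, since $tf'$ has a limit and that limit must be $0$.

### Existence

**Proposition 3.** *Let $P$ be a polynomial vector field on $\mathbb R^n$ with an isolated zero at $0$ and $\operatorname{ind}P\ne1$. Then $y'=P(y)$ has a nonzero solution with all $y_i\prec1$, both in $\mathbb T^n$ and in $\mathcal H^n$.*

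*Proof.* Let $k\subset\mathbb R$ be the countable field generated by the coefficients of $P$. Enumerate $k[X_1,\dots,X_n]$ as $f_1,f_2,\dots$, starting with the coordinates. For $j\ge n$, let $C_j$ be the constant of Lemma 1 for $\{f_1,\dots,f_j\}$. Use Lemma 2 to choose a point $x^{(j)}$ and a scalar $c_j>0$ with
$$0<|x^{(j)}|\le1/\exp_j(C_j),$$
where $\exp_j$ is the $j$-th iterate of $\exp$.

Let $x,c,C$ be the classes of these sequences in a nonprincipal ultrapower ${}^*\mathbb R$. For every $f\in k[X]$,
$$\big|df_x(P(x))-c\,f(x)\log|f(x)|\big|\le cC\,|f(x)|.\tag{2}$$
In particular, $f(x)=0$ implies $df_x(P(x))=0$. So the ordered field $K=k(x)\subset{}^*\mathbb R$ has a derivation that vanishes on $k$ and satisfies $x'=P(x)$. Applying (2) to a numerator and a denominator gives
$$\big|a^\dagger/c-\log|a|\big|\le2C\qquad(a\in K^\times).\tag{3}$$

Put
$$\mathcal O=\{a\in{}^*\mathbb R:\ |a|\le\exp_m(C)\text{ for some }m\in\mathbb N\}.$$
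This is a convex subring closed under $\exp$. Give $K$ the valuation ring $\mathcal O\cap K$. Then $x\ne0$ and all $x_i\prec1$. We check the two axioms.

If $a>\mathcal O$, then $\log a>\mathcal O$. So $a'>0$ by (3).

If $0\ne b\prec1$, then $\log|b|\notin\mathcal O$, so $b^\dagger/c\notin\mathcal O$ by (3). If $a\preceq1$, then (3) gives
$$|a'|/c\le 1+a^2+2C|a|\in\mathcal O.$$
Hence $a'\prec b^\dagger$.

Thus $K$ is a pre-$H$-field. By (F1) it lies in an $H$-closed field $E$. Choose $i$ with $|x_i|$ maximal. Since $P(0)=0$, we have $x_i^\dagger\preceq1$. Every $a\prec1$ in $E$ therefore satisfies $a'\prec x_i^\dagger\preceq1$, so $E$ has small derivation.

The existence of the required solution is a sentence with parameters in $k$, and it holds in $E$. By (F2)–(F4) it holds in $\mathbb T$ and in $\mathcal H$. ∎

## 4. Rotating a solution

This section is needed only for the number $\nu-1$ in Theorem A. It makes sense of the substitution $t\mapsto e^{2\pi i}t$.

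**Proposition 4.** *Let $P$ be a complex polynomial vector field on $\mathbb C^n$ with an isolated zero of order at least $\nu\ge2$ at $0$. Then $y'=P(y)$ has $\nu-1$ nonzero solutions in $\mathcal H[i]^n$ that tend to $0$ and whose limits $\lim y/|y|$ are distinct points of one complex line.*

*Proof.* The index of $P$, viewed as a real field, is the length of its zero scheme at $0$, which is at least $2$. Proposition 3 gives a nonzero infinitesimal solution $y\in\mathbb T[i]^n$. Let $\mathfrak m w$ be its leading term, with $\mathfrak m$ a transmonomial and $w\in\mathbb C^n\setminus\{0\}$.

The inequalities $c|x|^L\le|P(x)|\le C|x|^\nu$ near $0$ remain true over the real closed field $\mathbb T$. They give $\mathfrak m^L\preceq\mathfrak m'\preceq\mathfrak m^\nu$. Integrating,
$$t^{-1/(\nu-1)}\preceq\mathfrak m\preceq t^{-1/(L-1)}.$$
Call a monomial $\mathfrak n$ *flat* if $t^{-\delta}\prec\mathfrak n\prec t^\delta$ for all real $\delta>0$. Then $\mathfrak m=t^{-\kappa}\mathfrak n$ with $\mathfrak n$ flat and $0<\kappa\le1/(\nu-1)$.

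By the construction of $\mathbb T$ [ADH1, Appendix A], the coordinates of $y$ lie in a Hahn field $\mathbb C[[G]]\subset\mathbb T[i]$ that is closed under differentiation and contains $t^{\mathbb R}$. The group $G$ is built in finitely many stages from the powers of an iterated logarithm $\ell$. The monomials of each stage have the form $\ell^re^f$, where $f$ is a series of infinitely large monomials from earlier stages.

Let $\mathbb F\subset\mathbb C[[G]]$ consist of the series supported on flat monomials, and put $\theta=t\,d/dt$. If $\mathfrak n$ is flat, then $\log\mathfrak n\prec\log t$, so $\theta\mathfrak n\prec\mathfrak n$. Also $\theta\mathfrak n\in\mathbb F$, by induction on the stage. Indeed, this is clear for $\ell^r$; and if $\ell^re^f$ is flat, the monomials of $f$ lie between $1$ and $\log t$, so they are flat.

We use the following standard fact ([H2]; see also [ADH4, §1]). If a linear operator $\theta$ on a Hahn field commutes with infinite sums and satisfies $\theta\mathfrak n\prec\mathfrak n$ for all monomials, then $(\theta^jf)_{j\ge0}$ is summable for every $f$.

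Hence $\sigma=\exp(2\pi i\theta)$ is defined on $\mathbb F$. It commutes with $\theta$ and preserves leading terms. It is a ring homomorphism by the Leibniz rule.

Every $f\preceq1$ in $\mathbb C[[G]]$ can be written uniquely as $\sum_{a\ge0}t^{-a}f_a+f_\infty$. Here $a$ runs over a well-ordered set of reals, $f_a\in\mathbb F$, and $f_\infty\prec t^{-N}$ for all $N$. The elements $f_\infty$ form a differential ideal in the ring of bounded series. Put
$$\sigma f=\sum_ae^{-2\pi ia}\,t^{-a}\,\sigma f_a .$$
This is a $\mathbb C$-algebra endomorphism of that ring. It commutes with $d/dt$, because $(t^{-a}f_a)'=t^{-a-1}(\theta-a)f_a$.

So $\sigma^jy$ is a solution with leading term $e^{-2\pi i\kappa j}\mathfrak mw$. The factors $e^{-2\pi i\kappa j}$ are distinct for $0\le j\le\nu-2$. For each such $j$, use (F2) to transfer to $\mathcal H$ the sentence: there are $y$ and $0<r\prec1$ with $y'=P(y)$ and $y-re^{-2\pi i\kappa j}w\prec r$. ∎

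## 5. Real vector fields

### Estimates along a solution

Let $P$ be a real or complex polynomial field with $P(0)=0$ and $|P(x)|\ge c|x|^L$ near $0$. We always take $L\ge2$ to be an integer. Let $\gamma\to0$ be a nonzero solution over $\mathcal H$ or $\mathcal H[i]$.

Let $\rho\in\mathcal H$ be the sum of the absolute values of the real coordinates of $\gamma$. These coordinates are eventually monotone, so $-\rho'$ is comparable to $|\gamma'|$. Consequently, for large $t$,
$$c\rho^L\le-\rho'\le C\rho,\qquad \rho^L\le C/t,\qquad\int_t^\infty\rho^L\le C\rho(t),\qquad \int_t^\infty|\gamma'|\le\rho(t).\tag{4}$$
The second estimate follows by integrating $(\rho^{1-L})'\ge c$. By the first, $\rho(t+s)$ and $\rho(t)$ are comparable for $|s|\le1$. The vectors $\gamma/|\gamma|$ and $\gamma'/|\gamma'|$ converge, since their real coordinates are bounded elements of $\mathcal H$.

From now on, $R$ is large and the constants $c,C$ are independent of $R$.

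**Lemma 5.** *Let $A$ be a bounded $n\times n$ matrix over $\mathcal H[i]$. After a permutation of the coordinates, there is a bounded lower unitriangular matrix $Q$ over $\mathcal H[i]$ such that*
$$B=Q^{-1}AQ-Q^{-1}Q'$$
*is bounded and upper triangular. Given a nonzero solution $u\in\mathcal H[i]^n$ of $u'=Au$, we may take $u/u_1$ as the first column of $Q$.*

*Proof.* A simple differential module over $\mathcal H[i]$ is the quotient of the operator ring by an irreducible operator. By (F4) it has dimension one. Hence $d/dt-A$ preserves a complete flag, which we may start with the line through $u$.

Take a basis adapted to the flag. Divide the first vector by a coordinate of largest modulus. Subtract multiples of it from the later vectors to clear that coordinate. Repeat with the second vector, and so on. After a permutation of the coordinates, these vectors form a lower unitriangular matrix $Q$ with entries of modulus at most $1$.

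Invariance of the flag says that $B$ is upper triangular. It is bounded because $Q^{-1}$ and $Q'$ are bounded. ∎

### Proof of Theorem B

The polynomial case is Proposition 3. In general, put $m=nL+2$ and let $P$ be the Taylor polynomial of $V$ of degree $2m$. It has the same index as $V$ and satisfies a lower bound with the same $L$. Take $\gamma\in\mathcal H^n$ from Proposition 3 and put $A=DP(\gamma)$. For continuous functions on $[R,\infty)$, set $\|u\|_d=\sup|u|/\rho^d$.

Let $b$ be a diagonal entry of the matrix $B$ of Lemma 5, and let $Y=\exp\int b$. The function $|Y|/\rho^d$ is eventually monotone, since its logarithmic derivative lies in $\mathcal H$. Solve $u'=bu+f$ by
$$u(t)=Y(t)\int_R^tf/Y\qquad\text{or}\qquad u(t)=-Y(t)\int_t^\infty f/Y,$$
according as that function is nonincreasing or increasing. By (4), $\|u\|_d\le C\|f\|_{d+L}$.

Back substitution in the triangular system gives a linear right inverse $T$ of $d/dt-A$ with
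$$\|Tf\|_m\le C\|f\|_{m+nL}.$$
Taking real parts, we may assume that $T$ preserves real functions.

Put $\mathcal N(u)=V(\gamma+u)-P(\gamma)-Au$. Then $\mathcal N(0)=O(\rho^{2m+1})$, and $D_u\mathcal N=O(\rho^m)$ for $|u|\le\rho^m$. Since $2m=m+nL+2$, both the size and the Lipschitz constant of $T\mathcal N$ on the ball $\|u\|_m\le1$ are at most $C\rho(R)^2$.

For large $R$, the map $T\mathcal N$ therefore has a fixed point $u$. Then $x=\gamma+u$ is a trajectory of $V$. It has the required properties because $x=\gamma+O(|\gamma|^2)$. ∎

### Proof of Corollary C

We have $\operatorname{ind}(-V)=(-1)^n\operatorname{ind}V$. For odd $n$ the two indices cannot both be $1$, which proves part 1.

A stable zero is not the limit of a nonconstant trajectory as $t\to-\infty$. So stability forces $\operatorname{ind}(-V)=1$, which proves part 3.

For part 2, suppose that $0$ is stable, and let $\Phi_t$ be the flow. By part 1 there is $p\ne0$ with $\Phi_t(p)\to0$ as $t\to+\infty$. By stability, $0$ has a forward invariant open neighbourhood $U$ whose closure is compact, lies in the domain of $V$, and misses $p$.

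The set $\Phi_t(U)\subset U$ has the same finite measure as $U$, so it is dense in $U$. Thus $\Phi_t(\overline U)=\overline U$. For large $t$ we have $\Phi_t(p)\in U$, and injectivity of the flow gives $p\in\overline U$. This is a contradiction. ∎

## 6. Proof of Theorem A

### Step 1. A polynomial model

Choose an integer $L\ge2$ with $|F(x)-x|\ge c|x|^L$ near $0$. This exponent remains valid after a change of coordinates. Put $m=6nL+2$.

Apply the Jordan decomposition to $F$ in the algebraic group of $2m$-jets. The semisimple part is linearizable. The unipotent part is the exponential of a nilpotent derivation that commutes with the semisimple part. So, after a polynomial change of coordinates,
$$F=S\circ\Phi_1+O(|x|^{2m+1}).\tag{5}$$
Here $S$ is diagonal, and $\Phi$ is the flow of a polynomial field $P$ with $P(0)=0$, nilpotent linear part, and $P(Sx)=SP(x)$.

The field $P$ is tangent to $W=\ker(S-I)\ne0$. Since $|\Phi_1(x)-x|\le C|P(x)|$, formula (5) gives $|P(x)|\ge c|x|^L$ on $W$. The linear part of $P|_W$ is singular, so its zero scheme at $0$ has length at least $2$. This length is its index. Proposition 3 gives a nonzero solution $\gamma\to0$ over $\mathcal H[i]$ with values in $W$. Define $\rho$ as in §5.

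Write $S=e^\Lambda$, where $\Lambda$ is scalar on each eigenspace of $S$ and zero on $W$. For $x\in W$, the matrix $DP(x)$ commutes with $S$, hence with $\Lambda$. Put $A(x)=DP(x)+\Lambda$. The system $u'=A(\gamma)u$ has the solution $\gamma'$, and its propagator from time $z$ to time $z+1$ is
$$M(z)=S\,D\Phi_1(\gamma(z)).$$
Apply Lemma 5 to $A(\gamma)$ with $u=\gamma'$, obtaining $Q$ and $B$.

### Step 2. Complex time

The matrix $Q^{-1}Q'$ is the strictly lower triangular part of $Q^{-1}A(\gamma)Q$, and $B$ is its upper triangular part. So $\xi=(\gamma,Q)$ is a bounded solution of an autonomous complex polynomial system, and $B$ is a polynomial in $\xi$. Moreover $\xi'(t)=O(1/t)$.

Follow the flow of this system in imaginary time. Gronwall's inequality gives
$$|\xi(t+i\eta)-\xi(t)|\le Ce^{C|\eta|}/t$$
as long as the right side is at most $1$. On $\Delta_R$ we have $|\eta|\le\varepsilon\log t$. Fix a sufficiently small $\varepsilon\le1/8$. Then, for large $R$, the solution $\xi$ extends holomorphically to $\Delta_R$, with
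$$\xi(z)=\xi(t)+O(t^{-1/2}),\qquad B(z)=B(t)+O(t^{-1/2})\qquad(z=t+i\eta).\tag{6}$$
Since $B$ is bounded, we may decrease $\varepsilon$ so that, for every diagonal entry $b$ of $B$, the function $Y=\exp\int b$ satisfies
$$t^{-1}|Y(t)|\le|Y(z)|\le t\,|Y(t)|.\tag{7}$$

Let $q=\gamma'/\gamma_1'$ be the first column of $Q$. Then
$$\gamma_1''=B_{11}\gamma_1',\qquad (DP(\gamma)-B_{11})q=q'.$$
On the real axis this gives $(DP(0)-B_{11})q=O(\rho+1/t)$. Since $DP(0)^n=0$ and $|q|\ge1$, it follows that $B_{11}^n=O(\rho+1/t)$.

By (4) and (6), $B_{11}(z)=O(t^{-\delta})$ on $\Delta_R$ for some $\delta>0$. Integrating vertically gives $\gamma_1'(z)/\gamma_1'(t)\to1$. Hence, uniformly as $z\to\infty$ in $\Delta_R$,
$$\gamma'(z)=\gamma'(t)+o(|\gamma'(t)|),\qquad\gamma(z)=\gamma(t)+o(\rho(t)).\tag{8}$$
The second formula follows by integrating the first along a horizontal ray, using (4) and (6).

### Step 3. The linear difference equation

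For holomorphic functions on $\Delta_R$, put $\|u\|_d=\sup|u(z)|/\rho(t)^d$.

**Lemma 6.** *Fix $d\ge0$ and $Y$ as in (7). For large $R$, the equation*
$$u(z+1)-\frac{Y(z+1)}{Y(z)}\,u(z)=f(z)$$
*has a holomorphic solution, linear in $f$, with $\|u\|_d\le C\|f\|_{d+6L}$.*

*Proof.* Assume $\|f\|_{d+6L}\le1$. Put
$$u=Yh,\qquad g(z)=\frac{f(z)}{Y(z+1)},\qquad w(t)=\frac{\rho(t)^d}{t^2|Y(t)|}.$$
By (4) and (7), $|g(z)|\le Ct^{-3}w(t)$. By (7), it suffices to solve
$$h(z+1)-h(z)=g(z),\qquad|h(z)|\le Ct\,w(t).$$

The logarithmic derivative $w^\dagger$ is a bounded element of $\mathcal H$. If $w^\dagger\le0$, take $h(z)=-\sum_{l\ge0}g(z+l)$.

Assume now that $w^\dagger>0$. Put $a(\eta)=Re^{|\eta|/\varepsilon}$ and $\chi(z)=\chi_0(t-a(\eta))$, where $\chi_0$ is a smooth cutoff equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Extend $\chi g$ and $g\,\bar\partial\chi$ by zero to $\mathbb C$. On $\Delta_R$ define
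$$h_0(z)=\sum_{l\ge1}(\chi g)(z-l)-\big((1-\chi)g\big)(z).$$
This locally Lipschitz function solves the difference equation. Since $w$ increases, $|h_0|\le Cw(t)$.

Its derivative $\bar\partial h_0$ is the restriction of the $1$-periodic function
$$\omega(z)=\sum_{l\in\mathbb Z}(g\,\bar\partial\chi)(z+l).$$
At most one term is nonzero, and $|\bar\partial\chi|\le Ca(\eta)$. Thus, with $\psi=\log w\circ a$,
$$|\omega(z)|\le C\,a(\eta)^{-2}e^{\psi(\eta)}.\tag{9}$$

We remove this error by a periodic correction. For $\eta\ne0$,
$$\psi'(\eta)=\operatorname{sgn}(\eta)\,p(a(\eta))/\varepsilon,\qquad p=tw^\dagger\in\mathcal H.$$
The positive function $p$ is eventually nondecreasing or has a finite limit. For large $R$ we therefore have $\psi'(\eta_2)\ge\psi'(\eta_1)-1$ whenever $\eta_2\ge\eta_1$. Integrating gives
$$\psi'(\beta)(\eta-\beta)\le\psi(\eta)-\psi(\beta)+|\eta-\beta|.\tag{10}$$

For $\zeta=\alpha+i\beta$ with $\beta\neq0$, put $j(\beta)=\lfloor\psi'(\beta)/2\pi\rfloor$. Define
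$$h_1(z)=\int_{\mathbb R}\int_0^1e^{-2\pi ij(\beta)(z-\zeta)}\cot\big(\pi(z-\zeta)\big)\,\omega(\zeta)\,d\alpha\,d\beta .$$
By (10), the exponential factor has modulus at most $e^{\psi(\eta)-\psi(\beta)+8|\eta|+8|\beta|}$. The cotangent is bounded away from its poles and integrable near them. Using (9) and $\varepsilon\le1/8$, we obtain
$$|h_1(z)|\le Ce^{\psi(\eta)+8|\eta|}\int_{\mathbb R}\int_0^1\big|\cot\pi(z-\zeta)\big|\,e^{-8|\beta|}\,d\alpha\,d\beta\le Ct\,w(t).$$

The kernel is meromorphic and $1$-periodic in $z$, with simple poles of residue $1/\pi$ at $\zeta+\mathbb Z$. So $h_1$ is $1$-periodic and $\bar\partial h_1=\omega$ as distributions. Hence $h=h_0-h_1$ is holomorphic and has the required properties. ∎

The matrix $Q(z+1)^{-1}M(z)Q(z)$ is the propagator of $u'=Bu$. It is bounded and upper triangular, with diagonal entries of the form $Y(z+1)/Y(z)$. Lemma 6 and back substitution give a linear operator $T$ with
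$$(Tf)(z+1)-M(z)(Tf)(z)=f(z),\qquad\|Tf\|_m\le C\|f\|_{m+6nL}.$$

### Step 4. The invariant curve

Put
$$\mathcal N(u)(z)=F\big(\gamma(z)+u(z)\big)-\gamma(z+1)-M(z)u(z).$$
We have $\gamma(z+1)=S\Phi_1(\gamma(z))$. By (5) and (8), $\mathcal N(0)=O(\rho^{2m+1})$, and $D_u\mathcal N=O(\rho^m)$ for $|u|\le\rho^m$.

Since $2m=m+6nL+2$, the size and the Lipschitz constant of $T\mathcal N$ on the ball $\|u\|_m\le1$ are at most $C\rho(R)^2$. For large $R$ there is a fixed point $u$. Then $\varphi=\gamma+u$ satisfies $F(\varphi(z))=\varphi(z+1)$.

By (8), $\varphi(z)=\gamma(t)+o(\rho(t))$. So $\varphi$ is eventually nonzero and tends to $0$, and $\varphi/|\varphi|$ tends to $v=\lim\gamma/|\gamma|$.

Each point of $\Delta_{2R}$ is the centre of a disc of fixed radius contained in $\Delta_R$. Cauchy's estimate gives $u'=O(\rho^m)$ there. This is $o(|\gamma'(t)|)$, because $m>L$.

Let $v_1=\lim\gamma'/|\gamma'|$. By (8), $\operatorname{Re}\langle\varphi',v_1\rangle>0$ on $\Delta_{R'}$ for large $R'$. This domain is convex, so integration along segments shows that $\langle\varphi,v_1\rangle$ is injective on it. Hence $\varphi$ is an injective immersion on $\Delta_{R'}$.

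Finally, suppose that $F-\mathrm{id}$ has order $\nu\ge2$. Then $S=I$ and $P$ has order $\nu$. Apply the construction to each of the $\nu-1$ solutions given by Proposition 4. Their limit directions are distinct unit vectors on one complex line. After increasing $R'$, the resulting curves lie in disjoint cones. ∎

## References

- [A1] M. Abate, *The residual index and the dynamics of holomorphic maps tangent to the identity*, Duke Math. J. 107 (2001).
- [A2] M. Abate, *Fatou flowers and parabolic curves*, arXiv:1501.02176.
- [AT] M. Abate, F. Tovena, *Parabolic curves in $\mathbb C^3$*, Abstr. Appl. Anal. (2003).
- [ADH1] M. Aschenbrenner, L. van den Dries, J. van der Hoeven, *Asymptotic Differential Algebra and Model Theory of Transseries*, Ann. of Math. Studies 195, 2017.
- [ADH2] Same authors, *On numbers, germs, and transseries*, Proc. ICM 2018; arXiv:1711.06936.
- [ADH3] Same authors, *The theory of maximal Hardy fields*, arXiv:2408.05232.
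- [ADH4] Same authors, *Differentially algebraic gaps*, Selecta Math. 11 (2005).
- [BC] M. Brion, J. Carrell, *The equivariant cohomology ring of regular varieties*, Michigan Math. J. 52 (2004).
- [Br] M. Brunella, *Instability of equilibria in dimension three*, Ann. Inst. Fourier 48 (1998), 1345–1357.
- [E] J. Écalle, *Les fonctions résurgentes III*, Publ. Math. Orsay, 1985.
- [GL] X. Gómez-Mont, I. Luengo, *Germs of holomorphic vector fields in $\mathbb C^3$ without a separatrix*, Invent. Math. 109 (1992).
- [Ha] M. Hakim, *Analytic transformations of $(\mathbb C^p,0)$ tangent to the identity*, Duke Math. J. 92 (1998).
- [HR] T. Hausel, K. Rychlewicz, *Spectrum of equivariant cohomology as a fixed point scheme*, arXiv:2212.11836.
- [Hi] H. Hironaka, *Resolution of singularities of an algebraic variety over a field of characteristic zero*, Ann. of Math. 79 (1964).
- [H1] J. van der Hoeven, *Transserial Hardy fields*, Astérisque 323 (2009).
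- [H2] J. van der Hoeven, *Operators on generalized power series*, Illinois J. Math. 45 (2001).
- [KT1] V. Kozlov, D. Treschev, *Instability of isolated equilibria of dynamical systems with invariant measure in spaces of odd dimension*, Math. Notes 65 (1999), 565–570.
- [KT2] V. Kozlov, D. Treschev, *Instability, asymptotic trajectories and dimension of the phase space*, Mosc. Math. J. 18 (2018), 681–692.
- [LS] O. Le Gal, F. Sanz Sánchez, *Trajectories of vector fields asymptotic to formal invariant curves*, Ergodic Theory Dynam. Systems 46 (2026).
- [LRSV] L. López-Hernanz, J. Ribón, F. Sanz Sánchez, L. Vivas, *Stable manifolds of biholomorphisms in $\mathbb C^n$ asymptotic to formal curves*, arXiv:2002.07102.
- [MR] S. Mongodi, M. Ruggiero, *Birational properties of tangent to the identity germs without non-degenerate singular directions*.
- [P] V. Palamodov, *Stability of motion and algebraic geometry*, Amer. Math. Soc. Transl. (2) 168 (1995).
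- [R] K. Rychlewicz, *Variations on cohomology rings and zero schemes*, arXiv:2510.17493.
- [X1] *A flower theorem in $\mathbb C^n$*, arXiv:2601.10235.
- [X2] *Local dynamics of tangent to the identity biholomorphisms in dimension two*, arXiv:2610.01520.
- [X3] *Zero-energy asymptotic motions and Arnold's instability problem*, arXiv:2611.19880.
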